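\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\Per}{Per}

\title[A variational principle for dynamical degrees]{A variational principle and an entropy formula for dynamical degrees in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic entropy, Dynamical degrees, Mixed volumes, Okounkov bodies, Rational maps, Relative dynamical degrees}
\subjclass[2020]{37F80, 14C17, 14E05, 52A39}

\begin{document}
\begin{abstract}
We give an exact formula, involving no iteration, for the dynamical degrees $\lambda_p$ of a dominant rational self-map $f$ of a $k$-dimensional variety in any characteristic. Put $\mu_p=\lambda_p/\lambda_{p-1}$. Then $\prod_p(1+t\mu_p)$ is the infimum of $(L+tf^*L)^k/(L^k)$ over all ample divisors $L$ on birational models. More precisely, every normalized mixed degree of $f$ is bounded below by a permanent in the $\mu_p$, and one sequence of polarizations attains all these bounds in the limit. The same holds for relative dynamical degrees. We also prove that $\log\max_p\lambda_p$ is the algebraic entropy of $f^*$ acting on the function field. The main tools are a permanent inequality for mixed volumes, Okounkov bodies, and Bezoutians.
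\end{abstract}
\maketitle

\section{Introduction}

Dynamical degrees are the basic numerical invariants of a rational self-map. Over $\mathbb{C}$, the logarithm of the largest one is the topological entropy if the map is holomorphic \cite{gromov,yomdin}, and bounds the entropy in general \cite{dinh-sibony}. Truong \cite{truong1} constructed them algebraically, together with the relative dynamical degrees of Dinh and Nguyen \cite{dinh-nguyen}. Truong \cite{truong2} and Dang \cite{dang} later removed all restrictions on the characteristic.

Let $X$ be a projective variety of dimension $k\geq1$ over an algebraically closed field $K$, and let $f:X\dashrightarrow X$ be a dominant rational map. A \emph{polarization} of $X$ is a nef and big real Cartier divisor class $L$ on some projective birational model of $X$. The pullback $f^*L$, taken on a model where $f$ becomes a morphism, is again a polarization. For $0\leq p\leq k$, put
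\begin{equation}\label{EqDef}
\deg_p(f,L)=\big((f^*L)^p\cdot L^{k-p}\big),\qquad \lambda_p(f)=\lim_{n\to\infty}\deg_p(f^n,L)^{1/n}.
\end{equation}
The limits exist, do not depend on $L$, and form a log-concave sequence. The quotients $\mu_p=\lambda_p(f)/\lambda_{p-1}(f)$ therefore satisfy $\mu_1\geq\dots\geq\mu_k>0$. They are the cohomological Lyapunov multipliers of Xie \cite{xie1}.

Much is now known about the sequences in \eqref{EqDef}. Xie \cite{xie1} found the exponential growth rates of the mixed intersection numbers of the classes $(f^n)^*L$, and deduced that dynamical degrees are lower semicontinuous. Hu \cite{hu} recently proved that $\deg_p(f^n,L)$ and $\lambda_p(f)^n$ differ by at most a polynomial factor. These results concern large $n$. For the map $f$ itself, the sharp Siu-type inequality of Jiang and Li \cite{jiang-li} gives
\begin{equation}\label{EqOld}
\binom kp\frac{\deg_p(f,L)}{(L^k)}\geq\lambda_p(f).
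\end{equation}
For birational maps of surfaces there is a better, exact relation: $\log\lambda_1(f)$ is the translation length of $f$ on a hyperbolic space of divisor classes \cite{bfj,cantat}. One may ask how small the degrees of $f$ can be made by a change of birational model in higher dimension, and whether the answer determines the dynamical degrees.

Our first main result answers this question for all rational maps.

\begin{theorem}\label{TheoremMain}
Let $f:X\dashrightarrow X$ be a dominant rational map of a projective variety of dimension $k$, over an algebraically closed field of any characteristic.

1. For every polarization $L$ and all integers $m_1,\dots,m_k\geq0$,
\begin{equation}\label{EqMain}
\frac{\big((f^{m_1})^*L\cdots(f^{m_k})^*L\big)}{(L^k)}\ \geq\ \frac1{k!}\sum_{\tau\in S_k}\mu_1^{m_{\tau(1)}}\cdots\mu_k^{m_{\tau(k)}}.
\end{equation}

2. There is a sequence of very ample divisors on birational models of $X$ along which the left side of \eqref{EqMain} converges to the right side, for all $m_1,\dots,m_k$.

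3. In particular, if $e_p$ is the $p$-th elementary symmetric polynomial, then for $0\leq p\leq k$ and $t\geq0$,
\[
\inf_L\binom kp\frac{\deg_p(f,L)}{(L^k)}=e_p(\mu_1,\dots,\mu_k),\qquad
\inf_L\frac{\big((L+tf^*L)^k\big)}{(L^k)}=\prod_{q=1}^k(1+t\mu_q).
\]
\end{theorem}

For a product of $k$ self-maps of curves, of degrees $\mu_1,\dots,\mu_k$, and a product polarization, \eqref{EqMain} is an equality. So in suitable polarizations every rational map has asymptotically the intersection numbers of such a product, even if it preserves no fibration.

The proof runs as follows. We attach to a convex body $k$ numbers whose product is its volume, and show that mixed volumes dominate the permanent of these numbers. We apply this to the Okounkov bodies of the classes $(f^n)^*L$ for a flag of hyperplane sections. Up to bounded factors, the numbers are then quotients of consecutive degrees of $f^n$. After averaging over $n$ the bounded factors disappear, which gives 1). For 2), we apply a polynomial in $f^*$ repeatedly to a polarization. By 1) the defect of each step is non-negative, while the total defect is sublinear in the number of steps.

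\begin{remarks}
1) The number $\lambda_p(f)$ is one of the $\binom kp$ terms of $e_p(\mu_1,\dots,\mu_k)$. Thus Theorem \ref{TheoremMain} is the optimal form of \eqref{EqOld}, and \eqref{EqOld} is never sharp for $0<p<k$.

2) If $f$ is birational, then $e_{k-1}(\mu)=\sum_q\mu_q^{-1}$. Since $(\log t)^2\leq t+t^{-1}-2$, every polarization satisfies
\[
\sum_{q=1}^k(\log\mu_q)^2\leq k\,\frac{\deg_1(f,L)+\deg_{k-1}(f,L)-2(L^k)}{(L^k)}.
\]

3) Apart from the case of surfaces, the closest earlier result we know is due to Krachun and Petrov \cite{krachun-petrov}. They proved that $\vol(A+TA)\geq\prod_i(1+|\alpha_i|)\vol(A)$ for a compact set $A$ and a linear map $T$ with eigenvalues $\alpha_i$. This corresponds to monomial maps and toric polarizations. Their argument relies on the invariant subspaces of $T$, which have no counterpart for a general rational map.

4) Our method is algebraic and does not cover non-projective K\"ahler manifolds. It also leaves open the comparison with $l$-adic cohomology raised in \cite{truong1}.
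\end{remarks}

As an application, we determine all the linear recursive inequalities that a polarization can satisfy.

\begin{corollary}\label{CorollaryBig}
Let $Q$ be a real polynomial. There is a polarization $L$ such that $Q(f^*)L$ is big if and only if $Q(\mu_q)>0$ for $q=1,\dots,k$.
\end{corollary}

Xie obtained inequalities of this kind for certain quadratic polynomials in a large iterate of $f$ in \cite{xie1}, and studied the case of endomorphisms in \cite{xie2}.

Our second main result is a counterpart of the Gromov--Yomdin theorem which involves only the function field. For a non-zero finite dimensional $K$-subspace $V\subset K(X)$, let $V_n$ be the span of the products $v_0\cdot f^*v_1\cdots(f^{n-1})^*v_{n-1}$ with $v_i\in V$. The sequence $\dim V_n$ is submultiplicative, so we can define
\[
h(f,V)=\lim_{n\to\infty}\frac1n\log\dim V_n,\qquad h(f)=\sup_Vh(f,V).
\]

\begin{theorem}\label{TheoremEntropy}
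Under the assumptions of Theorem \ref{TheoremMain},
\[
h(f)=\log\max_{0\leq p\leq k}\lambda_p(f)=\sum_{q=1}^k\log\max(1,\mu_q).
\]
The supremum is attained by every sufficiently large $V$.
\end{theorem}

For monomial maps and spaces spanned by monomials, this is the algebraic Yuzvinski formula for endomorphisms of $\mathbb{Z}^k$, see \cite{giordano-virili}. The growth of such spaces was studied by Keeler \cite{keeler} for automorphisms and by Rogalski \cite{rogalski} for birational maps of surfaces. The inequality $\leq$ comes from the volume growth of iterated graphs, as in \cite{gromov,dinh-sibony}. The new point is the opposite inequality.

Finally, the variational principle holds for semi-conjugate maps. Let $\pi:X\dashrightarrow Y$ and $g:Y\dashrightarrow Y$ be dominant rational maps with $\pi\circ f=g\circ\pi$, and suppose that $e=k-\dim Y\geq1$. We write $(L_1\cdots L_e)_\pi$ for intersection numbers on the generic fiber of $\pi$, and $\lambda_p(f|\pi)$ for the relative dynamical degrees.

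\begin{theorem}\label{TheoremRelative}
Theorem \ref{TheoremMain} remains true if $k$ is replaced by $e$, all intersection numbers by $(\cdots)_\pi$, and $\mu_q$ by $\lambda_q(f|\pi)/\lambda_{q-1}(f|\pi)$.
\end{theorem}

\section{Preliminaries on divisors and convex bodies}

This section involves no dynamics, apart from the conventions in its first subsection. Its goal is Proposition \ref{PropositionPermanent}. Varieties are integral, and no resolution of singularities is used.

\subsection{Polarizations}
We identify a class on a model of $X$ with its pullbacks to higher models. Finitely many polarizations always live on a common model, and any $k$ of them have a positive intersection number. With this convention $f^*$ is linear, it preserves pseudo-effective classes, and $(f^n)^*=(f^*)^n$. The projection formula gives
\begin{equation}\label{EqShift}
(f^*L_1\cdots f^*L_k)=\lambda_k(f)\,(L_1\cdots L_k),\qquad \lambda_k(f)=[K(X):f^*K(X)].
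\end{equation}

We use two inequalities for nef classes on a projective variety of dimension $k$. Both hold in any characteristic. The first is Siu's criterion \cite[Theorem 2.2.15]{lazarsfeld}: if $(A^k)>k(A^{k-1}\cdot B)$, then $A-B$ is big. The second is \cite[Theorem 3.5]{jiang-li}:
\begin{equation}\label{EqReverse}
(B^k)(N_1\cdots N_k)\leq\binom kp(N_1\cdots N_p\cdot B^{k-p})(B^p\cdot N_{p+1}\cdots N_k).
\end{equation}

\subsection{Mixed volumes}
A convex body is a compact convex subset of $\mathbb{R}^k$ with non-empty interior. We normalize the mixed volume by $\MV(A,\dots,A)=k!\vol(A)$. It is symmetric, monotone and continuous. For $k\geq2$ we have
\begin{equation}\label{EqArea}
\MV(A_1,\dots,A_k)=\int_{S^{k-1}}h_{A_1}\,dS,
\end{equation}
where $h_{A_1}$ is the support function and $S$ is a positive measure depending only on $A_2,\dots,A_k$. The mass of $S$ at a unit vector $v$ is the $(k-1)$-dimensional mixed volume of the faces of $A_2,\dots,A_k$ with outer normal $v$. See \cite[Section 5.1]{schneider}.

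Let $A$ be a convex body and let $\xi$ be a uniformly distributed random point of $A$. Let $a_q(\xi)$ be the $q$-dimensional volume of the section of $A$ through $\xi$ parallel to the last $q$ coordinate axes, and let $S_q(A)$ be the maximum of $a_q$. Define
\[
w_0(A)=1,\qquad w_q(A)=\exp\mathbb{E}\log a_q(\xi),\qquad r_q(A)=\frac{w_q(A)}{w_{q-1}(A)}\quad(1\leq q\leq k).
\]
Note that $r_1(A)\cdots r_k(A)=w_k(A)=\vol(A)$. The proof of the next lemma adapts to mixed volumes the classical matching of parallel sections used for the Brunn--Minkowski inequality by Kneser--S\"uss and Knothe, see \cite{schneider}.

\begin{lemma}\label{LemmaConvex}
a) We have $\binom kq^{-1}S_q(A)\leq w_q(A)\leq S_q(A)$.

b) For convex bodies $A_1,\dots,A_k\subset\mathbb{R}^k$,
\[
\MV(A_1,\dots,A_k)\geq\sum_{\tau\in S_k}\prod_{q=1}^kr_q(A_{\tau(q)}).
\]
\end{lemma}

\begin{proof}
a) The upper bound is clear. Let $A'$ be the projection of $A$ to the first $k-q$ coordinates. By Fubini's theorem, $\mathbb{E}(1/a_q)=\vol(A')/\vol(A)$. Hence $\log a_q$ is integrable, and Jensen's inequality gives $w_q(A)\geq\vol(A)/\vol(A')$. We conclude by the inequality $\vol(A')S_q(A)\leq\binom kq\vol(A)$ of Rogers and Shephard \cite{rogers-shephard}.

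b) We argue by induction on $k$. For $k=1$ both sides are the length of $A_1$. Let $k\geq2$. For $0<u<1$, define $x_j(u)$ by
\[
\vol\big(A_j\cap\{\xi_1\leq x_j(u)\}\big)=u\vol(A_j).
\]
Put $A_j(u)=A_j\cap\{\xi_1\geq x_j(u)\}$, and let $B_j(u)\subset\mathbb{R}^{k-1}$ be the section of $A_j$ at $\xi_1=x_j(u)$. The convex body $B_j(u)$ depends continuously on $u$, and $x_j'(u)=\vol(A_j)/\vol(B_j(u))$. Moreover, $B_j(u)$ is the face of $A_j(u)$ with outer normal $v=(-1,0,\dots,0)$.

Let $F(u)=\MV(A_1(u),\dots,A_k(u))$, and take $u<u'$. When $A_j(u)$ is replaced by $A_j(u')$, its support function increases nowhere, and drops by $x_j(u')-x_j(u)$ at $v$. We make these replacements one at a time. By \eqref{EqArea}, the difference $F(u)-F(u')$ is at least
\[
\sum_{j=1}^k\big(x_j(u')-x_j(u)\big)\MV\big(B_1(u'),\dots,B_{j-1}(u'),B_{j+1}(u),\dots,B_k(u)\big).
\]
Sum over finer and finer partitions of $[\epsilon,1-\epsilon]$, and then let $\epsilon\to0$. Since $0\leq F\leq\MV(A_1,\dots,A_k)$, this and the induction hypothesis give
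\begin{align*}
\MV(A_1,\dots,A_k)&\geq\sum_{j=1}^k\int_0^1x_j'(u)\MV\big(B_i(u):i\neq j\big)\,du\\
&\geq\sum_{\tau\in S_k}\int_0^1x_{\tau(k)}'(u)\prod_{q=1}^{k-1}r_q\big(B_{\tau(q)}(u)\big)\,du.
\end{align*}
A uniform point of $A_j$ is obtained by choosing $u$ uniformly and then a uniform point of $B_j(u)$. Hence $\int_0^1\log w_q(B_j(u))\,du=\log w_q(A_j)$ for $q\leq k-1$. It follows that
\[
\int_0^1\log r_q(B_j(u))\,du=\log r_q(A_j)\quad(q<k),\qquad\int_0^1\log x_j'(u)\,du=\log r_k(A_j).
\]
Jensen's inequality $\int\varphi\geq\exp\int\log\varphi$, applied for each $\tau$, finishes the proof.
\end{proof}

\subsection{Okounkov bodies}
Let $Z$ be a projective variety of dimension $k$, and let $H$ be very ample on $Z$. Choose a flag $Z=Y_k\supset\dots\supset Y_1\supset Y_0$ as follows. For $q\geq1$, the subvariety $Y_q$ is cut out by the first $k-q$ of $k-1$ general sections of $H$, and $Y_0$ is a general point of $Y_1$. By Bertini's theorems the $Y_q$ are integral, and smooth at $Y_0$.

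A non-zero section $s$ of a line bundle has a valuation $\nu(s)\in\mathbb{N}^k$. One records its order along $Y_{k-1}$, divides by that power of the equation of $Y_{k-1}$, restricts to $Y_{k-1}$, and repeats. For an ample line bundle $L$, the Okounkov body $\Delta(L)$ is the closed convex hull of the points $\nu(s)/m$ with $0\neq s\in H^0(Z,mL)$. The valuation takes exactly $h^0(Z,mL)$ values on $H^0(Z,mL)\setminus\{0\}$, and $\vol\Delta(L)=(L^k)/k!$, see \cite{lazarsfeld-mustata}. Flags of hyperplane sections were used to compare intersection numbers in \cite{lehmann-xiao,jiang-li}, and the following observation is in that spirit.

\begin{lemma}\label{LemmaSections}
For $L$ ample and $1\leq q\leq k$, we have $q!\,S_q(\Delta(L))=(L^q\cdot H^{k-q})$.
\end{lemma}

\begin{proof}
Let $\Delta_q$ be the Okounkov body of $L|_{Y_q}$. Its volume is $(L^q\cdot H^{k-q})/q!$, so it suffices to prove
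\[
\{0\}\times\Delta_q\subset\Delta(L)\subset\mathbb{R}^{k-q}\times\Delta_q.
\]
For large $m$, sections of $mL|_{Y_q}$ extend to $Z$. This gives the first inclusion.

For $i\geq2$, the subscheme $Y_{i-1}$ is an integral Cartier divisor on $Y_i$, of class $H$. Hence the first $k-q$ steps of the above procedure turn a section of $mL$ into a non-zero regular section of $(mL-aH)|_{Y_q}$, for some $a\geq0$. Multiply it by a section of $aH$ which does not vanish at $Y_0$. We get a section of $mL|_{Y_q}$ with the same valuation, and this gives the second inclusion.
\end{proof}

We claim no novelty for the next lemma, compare \cite{wilms}. We include a proof by a standard Gr\"obner degeneration.

\begin{lemma}\label{LemmaGroebner}
For ample line bundles $L_1,\dots,L_k$, we have
\[
(L_1\cdots L_k)\geq\MV(\Delta(L_1),\dots,\Delta(L_k)).
\]
\end{lemma}

\begin{proof}
Take $m$ such that all $mL_j-H$ are very ample, and let $E_j\subset\mathbb{N}^k$ be the set of valuations of non-zero sections of $mL_j$. It contains $0$ and the standard basis vectors, since these are valuations of sections of $H$. Fix local equations of the flag and trivializations of the $L_j$ at $Y_0$. The procedure defining $\nu(s)$ then ends with a non-zero scalar, the leading coefficient of $s$, and leading coefficients are multiplicative. Choose a basis $(s_{j,a})_{a\in E_j}$ of $H^0(Z,mL_j)$ such that $s_{j,a}$ has valuation $a$ and leading coefficient $1$.

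These bases embed $Z$ in a product of $k$ projective spaces, with hyperplane classes $h_1,\dots,h_k$. Let $I\subset K[T_{j,a}]$ be the multihomogeneous ideal of $Z$. Give $T_{j,a}$ the weight $a$. For a multihomogeneous $G\neq0$, let $\mathrm{in}(G)$ be the sum of its terms of lexicographically smallest weight. The polynomials $\mathrm{in}(G)$ with $G\in I$ span an ideal having the same multigraded Hilbert function as $I$. The subscheme $Z_0$ which it defines therefore has the same multigraded Hilbert polynomial as $Z$. So $\dim Z_0=k$ and
\[
(h_1\cdots h_k\cdot[Z_0])=m^k(L_1\cdots L_k).
\]

If $G\in I$, the coefficients of $\mathrm{in}(G)$ add up to zero. Otherwise their sum would be the leading coefficient of the zero section $G(s_{j,a})$. Hence $Z_0$ contains the closure $W$ of the torus $(K^*)^k$, embedded by the monomials $(z^a)_{a\in E_j}$. As $\dim W=k$ and the $h_j$ are nef,
\[
m^k(L_1\cdots L_k)\geq(h_1\cdots h_k\cdot W)=\MV(\mathrm{conv}\,E_1,\dots,\mathrm{conv}\,E_k).
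\]
The equality is the Bernstein--Kushnirenko formula \cite[Section 5.4]{fulton}. Finally, $\frac1m\mathrm{conv}\,E_j$ converges to $\Delta(L_j)$ when $m=n!$ tends to infinity.
\end{proof}

\subsection{A lower bound for intersection numbers}
In the next statement it is essential that i) and iii) lose no constant factor.

\begin{proposition}\label{PropositionPermanent}
Let $H,L_0,\dots,L_N$ be nef and big real classes on a projective variety of dimension $k$ over an algebraically closed field. There are numbers $s_q(j)>0$, for $1\leq q\leq k$ and $0\leq j\leq N$, such that:

i) $s_1(j)\cdots s_k(j)=(L_j^k)$;

ii) $2^{-k}(L_j^q\cdot H^{k-q})\leq s_1(j)\cdots s_q(j)\leq(L_j^q\cdot H^{k-q})$ for $1\leq q\leq k$;

iii) for all indices $j_1,\dots,j_k$,
\[
(L_{j_1}\cdots L_{j_k})\geq\frac1{k!}\sum_{\tau\in S_k}\prod_{q=1}^ks_q(j_{\tau(q)}).
\]
\end{proposition}

\begin{proof}
If all the classes are very ample, take $s_q(j)=q\,r_q(\Delta(L_j))$ and apply Lemmas \ref{LemmaConvex}, \ref{LemmaSections} and \ref{LemmaGroebner}.

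The statement is invariant under scaling. If $L_j$ is multiplied by $a>0$, multiply each $s_q(j)$ by $a$. If $H$ is multiplied by $b>0$, multiply $s_1(j)$ by $b^{k-1}$ and the other $s_q(j)$ by $b^{-1}$, for all $j$. So the proposition holds for ample rational classes.

In general, approximate the given classes by ample rational ones. By ii), the corresponding numbers $s_q(j)$ stay in a compact subset of $(0,\infty)$. Any limit point satisfies i)--iii).
\end{proof}

\section{The variational principle}\label{SectionMain}

We first prove the lower bound in Theorem \ref{TheoremMain}, then recall an upper bound with a subexponential loss, and finally combine the two. For $m=(m_1,\dots,m_k)\in\mathbb{N}^k$, we denote the left side of \eqref{EqMain} by $I_L(m)$ and the right side by $\Per(m)$.

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{TheoremMain}, part 1]
Fix $L$ and $m$, and let $N$ be a large integer. On a common model, apply Proposition \ref{PropositionPermanent} to $H=L$ and to the classes $L_j=(f^j)^*L$ with $0\leq j\leq N+\max_im_i$. By \eqref{EqShift}, i) and iii), for $0\leq n<N$ we have
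\[
I_L(m)=\frac{(L_{n+m_1}\cdots L_{n+m_k})}{(L_n^k)}\geq\frac1{k!}\sum_{\tau\in S_k}\prod_{q=1}^k\frac{s_q(n+m_{\tau(q)})}{s_q(n)}.
\]
Average over $n$, and for each $\tau$ bound the arithmetic mean below by the geometric mean. This gives
\begin{equation}\label{EqAverage}
I_L(m)\geq\frac1{k!}\sum_{\tau\in S_k}\prod_{q=1}^kG_q(m_{\tau(q)}),
\end{equation}
where
\[
G_q(a)=\Big(\prod_{n=0}^{N-1}\frac{s_q(n+a)}{s_q(n)}\Big)^{1/N}=\Big(\prod_{i=0}^{a-1}\frac{s_q(N+i)}{s_q(i)}\Big)^{1/N}.
\]
Put $\delta_0(j)=1$ and $\delta_q(j)=\deg_q(f^j,L)$ for $q\geq1$. The numbers $s_q(j)$ depend on $N$, but ii) gives the uniform bounds
\[
2^{-k}\frac{\delta_q(j)}{\delta_{q-1}(j)}\leq s_q(j)\leq2^k\frac{\delta_q(j)}{\delta_{q-1}(j)}.
\]
By \eqref{EqDef}, for fixed $i$ we get $s_q(N+i)^{1/N}\to\mu_q$ and $s_q(i)^{1/N}\to1$ as $N\to\infty$. Thus $G_q(a)\to\mu_q^a$, and \eqref{EqAverage} becomes $I_L(m)\geq\Per(m)$.
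\end{proof}

\subsection{Growth of mixed degrees}
The following estimate is essentially contained in \cite{xie1}.

\begin{lemma}\label{LemmaUpper}
For every polarization $L$ and every $\epsilon>0$, there is a constant $C$ such that $I_L(m)\leq C(1+\epsilon)^{\max_im_i}\Per(m)$ for all $m\in\mathbb{N}^k$.
\end{lemma}

\begin{proof}
We may assume $m_1\geq\dots\geq m_k$. Let $m^{(p)}$ be obtained from $m$ by replacing each of its first $p$ entries by $m_p$. For $p<k$, apply \eqref{EqReverse} to the classes occurring in $I_L(m^{(p)})$, with $B=(f^{m_{p+1}})^*L$. Using \eqref{EqShift}, we get
\[
I_L(m^{(p)})\leq\binom kp\frac{\deg_p(f^{m_p-m_{p+1}},L)}{(L^k)}\,I_L(m^{(p+1)}).
\]
We have $m^{(1)}=m$ and $I_L(m^{(k)})=\lambda_k(f)^{m_k}$. Also, $\deg_p(f^a,L)$ is at most a constant times $(1+\epsilon)^a\lambda_p(f)^a$. Hence
\[
I_L(m)\leq C'(1+\epsilon)^{m_1}\lambda_k(f)^{m_k}\prod_{p<k}\lambda_p(f)^{m_p-m_{p+1}}=C'(1+\epsilon)^{m_1}\prod_{q=1}^k\mu_q^{m_q}.
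\]
The last product is one of the terms of $k!\Per(m)$.
\end{proof}

Call a polynomial $P=\sum_ja_jt^j$ \emph{positive} if it is non-zero and all $a_j\geq0$. Then $PL=\sum_ja_j(f^j)^*L$ is a polarization. Define
\[
\mathcal{N}(P)=\prod_{q=1}^kP(\mu_q),\qquad \mathcal{E}(P,L)=\log\frac{\big((PL)^k\big)}{\mathcal{N}(P)\,(L^k)}.
\]

\begin{lemma}\label{LemmaDefect}
Let $P,R$ be positive polynomials and $L$ a polarization.

a) $\mathcal{E}(P,L)\geq0$.

b) $\mathcal{E}(PR,L)=\mathcal{E}(P,L)+\mathcal{E}(R,PL)$.

c) $\mathcal{E}(P^n,L)=o(n)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Expanding the products, we find
\[
\frac{\big((PL)^k\big)}{(L^k)}=\sum_ma_{m_1}\cdots a_{m_k}I_L(m),\qquad\mathcal{N}(P)=\sum_ma_{m_1}\cdots a_{m_k}\Per(m).
\]
So a) follows from part 1 of Theorem \ref{TheoremMain}. The same expansions for $P^n$ and Lemma \ref{LemmaUpper} give $\mathcal{E}(P^n,L)\leq\log C+n\deg(P)\log(1+\epsilon)$, which proves c). Part b) holds because $(PR)L=R(PL)$ and $\mathcal{N}$ is multiplicative.
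\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Theorem \ref{TheoremMain}, parts 2 and 3]
Let $H$ be an ample divisor on $X$ and $P$ a positive polynomial. By Lemma \ref{LemmaDefect},
\[
\sum_{i=0}^{n-1}\mathcal{E}(P,P^iH)=\mathcal{E}(P^n,H)=o(n),
\]
so $\inf_i\mathcal{E}(P,P^iH)=0$. Enumerate the positive polynomials with integer coefficients as $P_1,P_2,\dots$. For each $n$ we can thus find a nef and big Cartier divisor $D_n$, on some model, with $\mathcal{E}(P_1\cdots P_n,D_n)<1/n$. By parts a) and b) of the lemma,
\[
0\leq\mathcal{E}(P_i,D_n)<1/n\qquad(1\leq i\leq n).
\]
Hence $((PD_n)^k)/(D_n^k)\to\mathcal{N}(P)$ for every positive $P$ with integer coefficients.

Given $m$ and a non-empty set $J\subset\{1,\dots,k\}$, let $R_J=\sum_{j\in J}t^{m_j}$. Inclusion--exclusion for symmetric multilinear forms gives
\[
k!\,I_L(m)=\sum_J(-1)^{k-|J|}\frac{\big((R_JL)^k\big)}{(L^k)},\qquad k!\Per(m)=\sum_J(-1)^{k-|J|}\mathcal{N}(R_J).
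\]
Therefore $I_{D_n}(m)\to\Per(m)$ for all $m$.

Now add to $D_n$ a small ample rational class, changing $I_{D_n}(m)$ by less than $1/n$ for all $m$ with entries at most $n$. Then replace the result by a very ample multiple, which does not change these ratios. This proves part 2.

For part 3, take $m=(1,\dots,1,0,\dots,0)$ with $p$ entries equal to $1$. Then $\binom kp\Per(m)=e_p(\mu_1,\dots,\mu_k)$. Since one sequence works for all $p$, both formulas follow.
\end{proof}

\section{Recursive inequalities}

\begin{proof}[Proof of Corollary \ref{CorollaryBig}]
Write $Q=P-R$ with $P$ and $R$ positive.

Suppose that $Q(\mu_q)>0$ for all $q$. Fix $n$ such that $\sum_q(R(\mu_q)/P(\mu_q))^n<1$. Let $D$ run through the sequence given by Theorem \ref{TheoremMain}, and put $A=P^nD$ and $B=R^nD$. By multilinearity,
\[
\frac{k(A^{k-1}\cdot B)}{(A^k)}\longrightarrow\sum_{q=1}^k\Big(\frac{R(\mu_q)}{P(\mu_q)}\Big)^n<1.
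\]
By Siu's criterion, $A-B$ is big for some $D$. The polarization $L=\big(\sum_{i=0}^{n-1}P^iR^{n-1-i}\big)D$ satisfies $Q(f^*)L=A-B$.

Conversely, suppose that $Q(f^*)L$ is big. Choose $\epsilon>0$ such that $PL-TL$ is pseudo-effective, where $T=(1+\epsilon)R$. Applying the positive polynomial $\sum_iP^iT^{n-1-i}$, we see that $P^nL-T^nL$ is pseudo-effective for all $n$. The volume of $(P^n+T^n)L$ is then at most that of $2P^nL$. Both classes are nef, so Lemma \ref{LemmaDefect} yields
\[
\prod_{q=1}^k\big(P(\mu_q)^n+T(\mu_q)^n\big)\leq2^k\,\frac{\big((P^nL)^k\big)}{(L^k)}=e^{o(n)}\prod_{q=1}^kP(\mu_q)^n.
\]
It follows that $T(\mu_q)\leq P(\mu_q)$, that is, $Q(\mu_q)\geq\epsilon R(\mu_q)>0$, for all $q$.
\end{proof}

For example, take $Q=(t-1)^2$. A birational map $f$ has no multiplier equal to $1$ if and only if $f^*L+(f^{-1})^*L-2L$ is big for some polarization $L$.

\section{The entropy formula}

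To prove Theorem \ref{TheoremEntropy} we need exponentially many independent functions on a long orbit segment, each of bounded degree in every single time step. They come from the following form of the duality of Scheja and Storch \cite{scheja-storch}.

\begin{lemma}\label{LemmaBezoutian}
Let $g_1,\dots,g_M\in K[x_1,\dots,x_M]$, and let $\mathrm{Spec}\,A$ be a finite open subscheme of the scheme $\{g_1=\dots=g_M=0\}$. Divide the variables into blocks. Then $A$ is spanned by polynomials whose degree in each block is at most the sum of the degrees of $g_1,\dots,g_M$ in that block.
\end{lemma}

\begin{proof}
By taking divided differences in one variable at a time, write
\[
g_i(x)-g_i(y)=\sum_jg_{ij}(x,y)(x_j-y_j).
\]
The degree of $g_{ij}$ in each block of $x$ is at most that of $g_i$. Write $B=\det(g_{ij})=\sum_\alpha b_\alpha(x)y^\alpha$. The $b_\alpha$ satisfy the required bounds, and we claim that they span $A$.

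Let $J\subset A\otimes_KA$ be the ideal generated by the $x_j-y_j$. We first check, at each point of $\mathrm{Spec}(A\otimes_KA)$, that $B$ generates the annihilator of $J$. Off the diagonal $J$ is the unit ideal, and $B=0$ by Cramer's rule. At a point of the diagonal, consider the corresponding local ring of $A[x]$, where $y$ denotes the coordinates of $A$. It is Cohen--Macaulay of dimension $M$, so both $(g_i(x))_i$ and $(x_j-y_j)_j$ are regular sequences in it. They are related by $g_i(x)=\sum_jg_{ij}(x_j-y_j)$. Wiebe's lemma \cite[Corollary 2.3.10]{bruns-herzog} states that in this situation $(g(x)):(x-y)=(g(x),B)$, as required.

Identify $A\otimes_KA$ with $\mathrm{Hom}_K(A^\vee,A)$, where $A^\vee$ is the $K$-linear dual. The annihilator of $J$ becomes $\mathrm{Hom}_A(A^\vee,A)$, so $B$ generates this $A$-module. The algebra $A$ is locally a complete intersection, hence $A^\vee\cong A$. Therefore $B:A^\vee\to A$ is an isomorphism. Its image lies in the span of the $b_\alpha$.
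\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremEntropy}]
Put $\Lambda=\max_p\lambda_p(f)$. As the $\mu_q$ are non-increasing, $\Lambda=\prod_q\max(1,\mu_q)$.

We first show that $h(f,V)\leq\log\Lambda$. Enlarging $V$, we may assume that it contains $1$ and generates $K(X)$. Let $L$ be the hyperplane class of the projective model defined by $V$. The space $V_n$ maps $X$ birationally onto a non-degenerate variety in $\mathbb{P}^{\dim V_n-1}$, whose hyperplane class is $M_n=\sum_{j<n}(f^j)^*L$. The degree of a non-degenerate variety exceeds its codimension, so $\dim V_n\leq(M_n^k)+k$. If all $m_i<n$, then $\Per(m)\leq\Lambda^n$. Lemma \ref{LemmaUpper} therefore gives $(M_n^k)\leq Cn^k(1+\epsilon)^n\Lambda^n$, and the upper bound follows.

For the lower bound, we use that $K$ is perfect to write $K(X)=K(u_0,\dots,u_k)$. The $u_i$ satisfy one irreducible relation $\phi(u)=0$. Let $X_0\subset\mathbb{A}^{k+1}$ be this hypersurface, and let $L$ be the hyperplane class of its closure in $\mathbb{P}^{k+1}$. Write $f^*u_i=a_i(u)/b(u)$, and let $d$ bound the degrees of the polynomials $\phi$, $a_i$ and $b$. Let $V$ be the span of the monomials in $u$ of degree at most
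\[
C_0=(k+2)d+2k+1.
\]
We will prove that
\begin{equation}\label{EqEntropy}
\dim V_{n+1}\geq\deg_p(f^n,L)\qquad(n\geq1,\ 0\leq p\leq k).
\end{equation}
This gives $h(f,V)\geq\log\Lambda$, and the same bound for all larger spaces.

Take blocks $u^{(0)},\dots,u^{(n)}$ of $k+1$ variables each, and consider the equations
\begin{equation}\label{EqOrbit}
\phi(u^{(0)})=0,\qquad b(u^{(j)})\,u_i^{(j+1)}-a_i(u^{(j)})=0\quad(0\leq j<n,\ 0\leq i\leq k).
\end{equation}
In the open set where $b(u^{(0)})\cdots b(u^{(n-1)})\neq0$, they define a scheme $U$ which projects isomorphically onto a dense open subset of $X_0$. On $U$ we have $u_i^{(j)}=(f^j)^*u_i$.

Add $k-p$ general affine linear equations in $u^{(0)}$ and $p$ general affine linear equations in $u^{(n)}$. On the closure of $U$ in $(\mathbb{P}^{k+1})^{n+1}$, these are general members of base point free linear systems. Hence they cut out a finite scheme $\mathrm{Spec}\,A$, which is contained in $U$. Since $U$ is Cohen--Macaulay, $\dim_KA=\deg_p(f^n,L)$. This holds also when $f$ is inseparable and $A$ is not reduced.

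We now have $1+n(k+1)+k=(n+1)(k+1)$ equations in as many variables, and $\mathrm{Spec}\,A$ is open in their zero scheme. Each block occurs in at most two steps of \eqref{EqOrbit}, so the sum of the degrees of all the equations in any one block is at most $C_0$. By Lemma \ref{LemmaBezoutian}, $A$ is spanned by polynomials of degree at most $C_0$ in each block. The restrictions of these polynomials to $U$ form the space $V_{n+1}$. This proves \eqref{EqEntropy}.
\end{proof}

\section{Relative dynamical degrees}

Let $\pi$, $g$ and $e$ be as in Theorem \ref{TheoremRelative}. Given finitely many polarizations, choose a common model $Z$ on which $\pi$ is a morphism. Its generic fiber $Z_\eta$ is an integral projective scheme of dimension $e$ over $K(Y)$, and $(L_1\cdots L_e)_\pi$ is the intersection number on $Z_\eta$. By \cite{truong1,truong2,dang}, for every polarization $L$,
\begin{equation}\label{EqRelativeDef}
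\lambda_p(f|\pi)=\lim_{n\to\infty}\big(((f^n)^*L)^p\cdot L^{e-p}\big)_\pi^{1/n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{TheoremRelative}]
Besides multilinearity, Section \ref{SectionMain} uses four facts about intersection numbers: \eqref{EqDef}, \eqref{EqShift}, \eqref{EqReverse} and Proposition \ref{PropositionPermanent}. The first is replaced by \eqref{EqRelativeDef}. We check the other three.

On suitable models, $f$ induces a generically finite morphism of degree $\lambda_k(f)$ between generic fibers. We apply the projection formula over the subfield $g^*K(Y)$ of $K(Y)$, and get
\[
(f^*L_1\cdots f^*L_e)_\pi=\frac{\lambda_k(f)}{[K(Y):g^*K(Y)]}\,(L_1\cdots L_e)_\pi.
\]
By \eqref{EqRelativeDef} the factor equals $\lambda_e(f|\pi)$. This is the analogue of \eqref{EqShift}.

Let $Z'$ be a reduced irreducible component of the base change of $Z_\eta$ to an algebraic closure of $K(Y)$. The components are conjugate, so
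\[
(L_1\cdots L_e)_\pi=c\,(L_1|_{Z'}\cdots L_e|_{Z'}),
\]
where the integer $c>0$ depends only on the extension $K(X)/K(Y)$. Polarizations restrict to nef and big classes on $Z'$. Hence \eqref{EqReverse} and Proposition \ref{PropositionPermanent} apply on $Z'$. The factor $c$ cancels in \eqref{EqReverse} and in the ratios $I_L(m)$, and it does not affect growth rates. So the proofs in Section \ref{SectionMain} apply with $e$ in place of $k$.
\end{proof}

\section{Surfaces and threefolds}

We finish by writing out Theorem \ref{TheoremMain} in low dimensions, with $\lambda_p=\lambda_p(f)$.

\subsection{The case of surfaces}
For every dominant rational self-map of a surface,
\[
\inf_L\frac{2(f^*L\cdot L)}{(L^2)}=\lambda_1+\frac{\lambda_2}{\lambda_1}.
\]
When $f$ is birational, this says that the infimum of $(f^*L\cdot L)/(L^2)$ is $\cosh\log\lambda_1$. We recover the description of $\log\lambda_1$ as a translation length.

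\subsection{The case of threefolds}
For every dominant rational self-map of a threefold,
\begin{align*}
\inf_L\frac{3(f^*L\cdot L^2)}{(L^3)}&=\lambda_1+\frac{\lambda_2}{\lambda_1}+\frac{\lambda_3}{\lambda_2},\\
\inf_L\frac{3((f^*L)^2\cdot L)}{(L^3)}&=\lambda_2+\frac{\lambda_1\lambda_3}{\lambda_2}+\frac{\lambda_3}{\lambda_1}.
\end{align*}
Call these infima $a$ and $b$. Then $\lambda_1$ is the largest root of $t^3-at^2+bt-\lambda_3$, and $\lambda_2$ is the product of its two largest roots.

\end{document}
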